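\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\x}{\times}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Up}{\Upsilon}
\newcommand{\ph}{\varphi}
\newcommand{\barm}{\overline{M}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Essential projective flows]{Essential projective flows\\ on
curved analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

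\begin{abstract}
The projective Lichnerowicz conjecture, in its form for arbitrary affine
connections, predicts that a closed projective manifold is flat if it has
a flow of automorphisms which preserves no connection in the projective
class. We show that this fails for real analytic structures. There are
counterexamples in every dimension $n\geq 31$, and in all sufficiently
large dimensions there are counterexamples whose Weyl curvature vanishes
nowhere. Each of them is the union of two projective compactifications of
Ricci flat connections, for which the flow is affine.

Behind the examples is a local phenomenon. The isotropy group of an
analytic projective structure at a point of non--zero curvature need not
be linearizable. We obtain this from a linear action of $\R^2$ which has
an analytic invariant, but no non--constant regular rational invariant,
near a fixed point in projective space. The invariant is constructed from
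Kostant's theorem and Grauert's contraction criterion.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

Let $M$ be a manifold of dimension $n\geq 3$. A projective structure on
$M$ is a class of torsion free connections with the same unparametrized
geodesics. It is flat if its Weyl curvature vanishes, and a group of
automorphisms is called \emph{essential} if it preserves no connection in
the class. The basic examples come from compactification. The
translations of $\R^n$ preserve the flat connection, but once the
hyperplane at infinity is added they preserve only its projective class.
\v Cap and Gover \cite{CG} extended this way of attaching a boundary to
curved connections. They showed that Ricci flatness goes together with
the type of compactification seen in this example, which they call
projective compactness of order one. We ask whether a \emph{curved}
projective structure on a compact manifold can have essential
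automorphisms as well.

For Riemannian conformal structures the answer to the analogous question
is negative, as conjectured by Lichnerowicz and proved by Ferrand and
Obata \cite{Ferrand,Obata}. The projective Lichnerowicz conjecture
predicts the same answer: a closed projective manifold with an essential
flow of automorphisms should be flat. This general form is stated in
\cite{BD}, see also \cite{Melnick} and the introduction of
\cite{Zeghib}. It is known for the projective classes of Riemannian
metrics \cite{Matveev} and of Lorentzian metrics \cite{BMR}. Without a
metric, Nagano and Ochiai \cite{NO} showed that a non--trivial flow which
is trivial to first order at a point forces flatness near that point, and
their method was extended to parabolic geometries in \cite{CM}. Rigidity
is most plausible in the real analytic category, where local flatness
propagates. For example, an analytic conformal vector field of an
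analytic Lorentzian metric is linearizable at its zeros unless the metric
is conformally flat \cite{FM1}, and the Lorentzian Lichnerowicz
conjecture holds for analytic three--manifolds \cite{FM2}.

In the opposite direction, the closest earlier work is that of Frances
\cite{Frances}, Case, Curry and Matveev \cite{CCM}, and Erickson
\cite{Erickson}. They construct closed curved parabolic geometries with
automorphisms that preserve no scale, which is the notion of essentiality
used in \cite{Alt}. For a projective structure this only says that no
volume density is preserved. An affine dilation already has that
property, so it is much weaker than the hypothesis of the conjecture.

We show that the conjecture is false for real analytic structures, and
that it remains false if the curvature is required to have no zeros. The
main result is Theorem \ref{main}. For each $n\geq31$ it provides a
closed connected analytic $n$--manifold $M$, an analytic projective
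structure on $M$, and a flow $\ph_\tau$ of automorphisms with the
following properties.
\begin{itemize}
\item The Weyl curvature is non--zero on a dense open set. For all
sufficiently large $n$, it can be arranged to be non--zero everywhere.
\item No $\ph_\tau$ with $\tau\neq0$ preserves a continuous linear
connection on $TM$, whether in the projective class or not.
\item A hypersurface divides $M$ into two pieces. Each is the projective
compactification, of order one, of a Ricci flat connection which is
preserved by the flow.
\end{itemize}
We have not tried to minimize the dimension, and we make no claim about
the version of the conjecture for pseudo--Riemannian metrics.

The program is to start from a flat structure with an essential flow and
to add an invariant tensor field to its connections. In the analytic
category cutoff functions are not available. Rational functions are of no
use either, since an invariant denominator gives rise to an invariant
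connection. Section \ref{2} overcomes this local difficulty.
\begin{itemize}
\item We describe a linear action of $\R^2$ on $\R^{15}$ with a fixed
vector at which all homogeneous invariant polynomials of positive degree
vanish. By Theorem \ref{thm-u} there is nevertheless a non--constant
analytic invariant of homogeneity zero. It is defined on an explicit
dense open cone which contains that vector.
\item In Theorem \ref{thm-iso} we deduce that, at a point of non--zero
Weyl curvature, an analytic projective structure can have a group of
isotropies which is not linearizable, although each of its elements is.
\end{itemize}
Section \ref{3} turns this into a closed manifold. We enlarge the
representation in two steps, so that a solvable group with a lattice acts
properly and cocompactly on an open cone. The flow is chosen in such a
way that an invariant connection would descend to the fixed point of the
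local example, where it cannot exist.

Several ideas are borrowed from other subjects. The behavior of our
polynomial invariants is modelled on Roberts' counterexample to Hilbert's
fourteenth problem \cite{Roberts}. That an analytic contraction need not
be algebraic is familiar from \cite{Grauert}. The quotients in Section
\ref{3} use the norm function of Kempf and Ness \cite{KN} for a graded
unipotent group, compare \cite{BDHK}, and the role of the flow is
suggested by the master spaces of \cite{Thaddeus}. Compact quotients of
complements of coordinate subspaces appear in \cite{LV,PU}, and lattices
built from algebraic units in \cite{OT}.

\section{Invariant projective structures without invariant
connections}\label{2}

\subsection{Projective structures on cones}\label{2.1}
Throughout, analytic means real analytic. For a torsion free connection
$\nabla$ and a one--form $\Up$, we write $\nabla+\Up$ for the
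projectively equivalent connection
$(a,b)\mapsto\nabla_ab+\Up(a)b+\Up(b)a$. The Weyl curvature is the
trace--free part of the curvature tensor. It depends only on the
projective class, and it equals the curvature if $\nabla$ is Ricci flat.
We need the following case of a definition from \cite[Section 2.1]{CG}.

\begin{definition}\label{def-pc}
A torsion free connection $\nabla$ on the interior of a manifold with
boundary is \emph{projectively compact of order one} if
$\nabla+d\rho/\rho$ extends smoothly to the boundary for local defining
functions $\rho$ of the boundary.
\end{definition}

Let $\VV$ be a real vector space of dimension $n+1$ with Euler vector
field $E$. For a cone $\Om\subset\VV\setminus\{0\}$ we put
$\Sph(\Om)=\Om/\R_+$. We only use open cones and their intersections with
closed half spaces. The following observation will exclude invariant
connections.

\begin{lemma}\label{lem-theta}
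A continuous linear connection $\nabla$ on $T\Sph(\Om)$ determines a
continuous one--form $\theta$ on $\Om$ with $\theta(E)=1$. Any linear
automorphism of $\VV$ which preserves $\nabla$ also preserves $\theta$.
In particular, $\theta$ is invariant under dilations.
\end{lemma}
\begin{proof}
Inserting $E$ into a constant volume form gives a nowhere vanishing
section $\nu$ of the pullback of $\La^nT^*\Sph(\Om)$ to $\Om$. Using the
pullback connection, define $\theta$ by
$\nabla\nu=(n+1)\theta\otimes\nu$. Since $\nu$ is homogeneous of degree
$n+1$ along rays, $\theta(E)=1$. A linear automorphism multiplies $\nu$
by a constant, which gives the second claim.
\end{proof}

Next we describe the deformation of the flat structure. Suppose that
$$
\VV=V\oplus V_1\oplus\R\oplus S^2W_0
$$
for vector spaces $V$, $V_1$, $W_0$, and let $s$ be the coordinate on the
summand $\R$. Let $Y\subset V\setminus\{0\}$ be an open cone, and let
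$w:Y\to W_0$ be analytic and homogeneous of degree zero. On an open cone
$\Om\subset\VV$ which projects into $Y$, we define a tensor field by
\begin{equation}\label{Gamma}
\Ga(a,b)=s\,dw(a)\odot dw(b)\in S^2W_0\subset\VV .
\end{equation}
It is dilation invariant and satisfies $\Ga(E,\cdot)=0$, so it descends
to $\Sph(\Om)$. A non--zero linear form $\ell$ on $V\oplus V_1$
identifies the part of $\Sph(\Om)$ where $\ell>0$ with an open subset of
the hyperplane $\{\ell=1\}$ in $\VV$. We write $D^\ell$ for the flat
connection of this hyperplane and put $\nabla^\ell=D^\ell+\Ga$.

\begin{lemma}\label{lem-def}
(i) We have $\nabla^{\ell'}=\nabla^\ell+d\rho/\rho$ with
$\rho=\ell/\ell'$. Thus the $\nabla^\ell$ define an analytic projective
structure on $\Sph(\Om)$, which is invariant under all linear
automorphisms preserving $\Om$ and $\Ga$.

(ii) Each $\nabla^\ell$ is Ricci flat, and the Weyl curvature is
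non--zero wherever $dw\neq0$.
\end{lemma}
\begin{proof}
Part (i) follows from the standard relation
$D^{\ell'}=D^\ell+d\rho/\rho$ between two affine charts. The charts with
$\ell\in V^*$ already cover $\Sph(\Om)$.

For (ii), note that the directions of $S^2W_0$ are tangent to
$\{\ell=1\}$. The tensor $\Ga$ takes values in these directions, is
constant along them, and vanishes when one of them is inserted. Hence the
curvature of $\nabla^\ell$ is
$$
R(a,b)c=(D^\ell_a\Ga)(b,c)-(D^\ell_b\Ga)(a,c).
$$
The map $a\mapsto R(a,b)c$ has values in $S^2W_0$ and vanishes on that
subspace, so its trace is zero. Finally,
$R(\partial_s,b)b=dw(b)\odot dw(b)$. As $dw(E)=0$, this is non--zero for
some $b$ tangent to the hyperplane whenever $dw\neq0$.
\end{proof}

\subsection{A representation of the plane}\label{2.2}
Let $\mathcal P$ be the algebra of real polynomials in two variables
$k_1,k_2$, truncated after degree four, and let $\fm$ be its maximal
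ideal. We write $p\in\fm$ as $p_1+p_2+p_3+p_4$, where $p_j$ is a binary
form of degree $j$. Let $U\cong\R^2$ be the additive group of linear
forms, and let $\om$ be the skew form on $U$ with $\om(k_1,k_2)=1$. On
the $15$--dimensional space $V=\fm\oplus\R$ we let $t\in U$ and
$\la\in\R_+$ act by
\begin{equation}\label{action}
t\cdot(p,v)=\big(e^tp,\ v+\om(t,p_1)\big),\qquad
g_\la(p,v)=\Big(\sum_j\la^{j-2}p_j,\ v\Big).
\end{equation}
Then $g_\la tg_\la^{-1}=\la t$, so this is a representation of
$B=U\rtimes\R_+$. We write $B_\C=U_\C\rtimes\C^*$ for the complexified
group.

By a \emph{$B$--module} we mean a finite dimensional representation in
which the $g_\la$ are diagonalizable with eigenvalues $\la^m$,
$m\in\mathbb Z$. The integers $m$ are the \emph{weights}, and the Lie
algebra of $U$ raises weights by one. In $V$, the components $p_1$,
$(p_2,v)$, $p_3$, $p_4$ have weights $-1,0,1,2$. We denote the weight
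space of weight $-1$ by $V_{-1}$. The vector $\mathbf e=(0,1)$ is fixed
by $B$.

\begin{lemma}\label{lem-e}
Every $U$--invariant linear form on $V$ vanishes on $\mathbf e$.
\end{lemma}
\begin{proof}
Such a form vanishes on all vectors $(tp,\om(t,p_1))$. In particular it
vanishes on $(k_1k_2,1)$ and on $(k_2k_1,-1)$, whose difference is
$2\mathbf e$.
\end{proof}

If $f$ is a homogeneous $U$--invariant polynomial, then the lemma applies
to its derivative at $\mathbf e$. By Euler's identity, $f(\mathbf e)=0$
unless $f$ is constant. In spite of this we will find an analytic
invariant of homogeneity zero on the $B$--invariant cone
\begin{equation}\label{Ydef}
Y=\{(p,v)\in V:(p_1,p_2,v)\neq0\}\setminus U\cdot V_{-1},
\end{equation}
which contains $\mathbf e$. The complement of $Y$ is semialgebraic of
codimension at least two, so $Y$ is connected.

\subsection{Polynomial invariants}\label{2.3}
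Consider the binary forms
$$
I=p_2^2-2p_1p_3,\qquad J=p_2^3-3p_1p_2p_3+3p_1^2p_4,
$$
where the products are not truncated. Infinitesimally, $t\in U$ changes
$p_j$ by $tp_{j-1}$, with $p_0=0$. It follows at once that the
coefficients of $I$ and $J$ are $B$--invariant. Let
$F=(F_1,\dots,F_{26})$ be the list of coefficients of $I^3$ and $J^2$.
These are $B$--invariant real polynomials of degree six in $p$.

A product of non--zero linear forms is non--zero. Having fixed norms, we
can therefore choose $c_0>0$ such that $|\om(t,p_1)|\leq c_0|tp_1|$ for
all complex linear forms $t$ and $p_1$. We put
$$
\mathcal C=\{(p,v)\in V_\C: c_0|p_2|<|v|\}.
$$

\begin{lemma}\label{lem-null}
(i) The zero set of $F$ in $\fm_\C$ is
$$
\mathcal N=\{p:p_1=p_2=0\}\cup\{e^tp_1:t,p_1\in U_\C\}.
$$

(ii) There is a constant $C$ such that for each
$p\in\fm_\C\setminus\mathcal N$ we have $|hp|^6\leq C|F(p)|$ for some
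$h\in B_\C$.

(iii) We have $Y=\{x\in V:F(x)\neq0\}\cup U\cdot(\mathcal C\cap V)$. In
particular, $Y$ is open.
\end{lemma}
\begin{proof}
(i) Clearly $F$ vanishes on $\mathcal N$. Conversely, let $I=J=0$. If
$p_1=0$, then $p_2=0$. Otherwise $p_1$ divides $p_2^2$, so $p_2=tp_1$ for
a linear form $t$, which is real if $p$ is real. After applying $-t$ we
have $p_2=0$, and then $I=J=0$ gives $p_3=p_4=0$.

(ii) Put $\mu(p)=\inf\{|hp|:h\in B_\C\}$. Using the $g_\la$ and part (i),
we see that $\mu=0$ on $\mathcal N$. Off $\mathcal N$ we have $\mu>0$,
since $F$ is invariant. The set $\{|p|=1,\ \mu(p)\geq1/2\}$ is compact
and disjoint from $\mathcal N$, so $|F|$ has a positive lower bound on
it. For $p\notin\mathcal N$ choose $h$ with $|hp|\leq2\mu(p)$, and apply
this bound to $hp/|hp|$.

(iii) By (i), $F$ vanishes on $V\setminus Y$. Let
$x=(p,v)\in\mathcal C\cap V$, so that $v\neq0$. If $t\cdot x$ has
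vanishing quadratic part, then $tp_1=-p_2$, and thus
$v+\om(t,p_1)\neq0$. Hence $x\notin U\cdot V_{-1}$, and $x\in Y$.
Conversely, if $x\in Y$ and $F(x)=0$, then (i) shows that some
$U$--translate of $x$ has $p_2=0$ and $v\neq0$.
\end{proof}

No power of $v$ can be completed to a homogeneous invariant, since such
an invariant would not vanish at $\mathbf e$. The key algebraic fact is
that the products $vF_a$ can be completed.

\begin{prop}\label{prop-G}
For each $a$ there is a real polynomial $R_a(p)$, homogeneous of degree
seven, such that $G_a=vF_a+R_a$ is $B$--invariant.
\end{prop}
\begin{proof}
We grade polynomials on $\mathcal P$ and on $\fm$ by giving the
coefficients of $p_j$ the \emph{order} $j$. A homogeneous polynomial of
degree $m$ on $\fm$ is invariant under the $g_\la$ if and only if it has
order $2m$. The derivation $\partial_t$ induced by $t\in U$ lowers the
order by one. We view $U$ as an abelian Lie algebra and say that a
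$q$--cochain has order $r$ if its values have order $r-q$. Then the
coboundary operator preserves the order.

We have to solve $\partial_tR_a=-\om(t,p_1)F_a$ with
$R_a\in S^7\fm^*$ of order $14$. Since $p_1$ and $F_a$ are
$U$--invariant, the right hand side is a one--cocycle of order $14$. So
it suffices to show that $H^1(U,S^7\fm^*)$ vanishes in order $14$.
Multiplication by the constant term of an element of $\mathcal P$ gives
an exact sequence of graded $U$--modules
$$
0\to S^6\mathcal P^*\to S^7\mathcal P^*\to S^7\fm^*\to0 .
$$
Thus it is enough that $H^1(U,S^7\mathcal P^*)$ and
$H^2(U,S^6\mathcal P^*)$ vanish in order $14$. This can be checked after
complexification.

Identify $\mathcal P^*_\C$ with the space of quartic forms in
$x_0,x_1,x_2$, by sending the functional
$p\mapsto\partial_{k_1}^i\partial_{k_2}^jp(0)$ to
$x_0^{4-i-j}x_1^ix_2^j$. Then $U$ acts through $x_0\partial_{x_1}$ and
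$x_0\partial_{x_2}$, which span the nilradical of a maximal parabolic
subalgebra of $\mathfrak{gl}(3,\C)$. The order is the degree in
$x_1,x_2$. The module $S^m\mathcal P^*_\C$ is a sum of irreducible
representations with highest weights $\mu_1\geq\mu_2\geq\mu_3\geq0$ of
sum $4m$. By Kostant's theorem \cite{Kostant}, the first and second
cohomology of such a representation are irreducible under
$\mathfrak{gl}(1)\oplus\mathfrak{gl}(2)$, with highest weights
$$
(\mu_2-1,\mu_1+1,\mu_3)\quad\text{and}\quad(\mu_3-2,\mu_1+1,\mu_2+1).
$$
The order is the sum of the last two entries. For $m=7$, the first
cohomology therefore has order $\mu_1+\mu_3+1\geq15$. For $m=6$, the
second cohomology has order $\mu_1+\mu_2+2\geq18$.
\end{proof}

We put $G=(G_1,\dots,G_{26})$ and compare the vectors $F$ and $G$.

\begin{lemma}\label{lem-lim}
Let $x_j\in V_\C$ be a sequence with $F(x_j)\neq0$, and put
$\epsilon_j=|F(x_j)|^7/|G(x_j)|^6\in(0,\infty]$.

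(i) If $x_j\to x\in Y$ and $F(x)=0$, then $\epsilon_j\to0$.

(ii) If $\epsilon_j\to0$ and $[F(x_j)]\to[f]$ in $\C P^{25}$, then
$[G(x_j)]\to[f]$.
\end{lemma}
\begin{proof}
Write $x_j=(p^j,v_j)$. By Lemma \ref{lem-null}(ii), some
$g_{\la_j}t_j\in B_\C$ moves $x_j$ to a point $(\tilde p^j,\tilde v_j)$
with $|\tilde p^j|^6\leq C|F(x_j)|$. Evaluating $G$ at this point gives
\begin{equation}\label{GvF}
G(x_j)=\tilde v_jF(x_j)+O\big(|F(x_j)|^{7/6}\big).
\end{equation}

(i) By Lemma \ref{lem-null}(iii) and invariance, we may assume that
$x=(p,v)\in\mathcal C$. Since $\tilde p^j\to0$, we have
$t_jp^j_1=\tilde p^j_2-p^j_2\to-p_2$. As
$\tilde v_j=v_j+\om(t_j,p^j_1)$, it follows that
$\liminf|\tilde v_j|\geq|v|-c_0|p_2|>0$. So \eqref{GvF} gives
$\epsilon_j=O(|F(x_j)|)$.

(ii) Rescaling $x_j$ changes neither the hypothesis nor the conclusion,
so we may assume that $|F(x_j)|=1$. Then $|G(x_j)|\to\infty$, while
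$G(x_j)-\tilde v_jF(x_j)$ is bounded. The claim follows.
\end{proof}

\subsection{An analytic invariant}\label{2.4}
We use two results from complex analysis. The first is Grauert's
contraction criterion \cite[\S\S2--3]{Grauert}. Let $Z$ be a compact
reduced complex space, and let $\Delta\subset Z$ be an effective Cartier
divisor without isolated points such that $\mathcal O(-\Delta)|_\Delta$
is ample. Then there is a holomorphic map $\pi:Z\to Z_0$ onto a compact
reduced complex space, with $\pi_*\mathcal O_Z=\mathcal O_{Z_0}$, which
collapses each connected component of $\Delta$ to a point and maps
$Z\setminus\Delta$ biholomorphically onto $Z_0\setminus\pi(\Delta)$.
These properties determine $\pi$. The second is Narasimhan's theorem
\cite{Narasimhan} that a complex space with a continuous strictly
plurisubharmonic exhaustion function is Stein. It has the following well
known consequence.

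\begin{lemma}\label{lem-Stein}
The fixed set $K$ of an antiholomorphic involution of a compact reduced
complex space has a Stein open neighborhood.
\end{lemma}
\begin{proof}
Cover $K$ by finitely many invariant open sets with local embeddings
$f^i$ into $\C^{m_i}$ which turn the involution into complex conjugation.
Choose smooth functions $\chi_i\geq0$ with compact support in these sets,
whose sum is positive on $K$. Put
$\psi=\sum_i\chi_i|\operatorname{Im}f^i|^2$. Near $K$, the zero set of
$\psi$ is $K$.

Consider a point of $K$, at which $\chi_1>0$, say. Use $f^1$ as a local
embedding, and extend the $\chi_i$ smoothly and the $f^i$ holomorphically
to a neighborhood in $\C^{m_1}$. All $\operatorname{Im}f^i$ vanish at the
point. So the Levi form of the resulting extension of $\psi$ at the point
is $\frac12\sum_i\chi_i|df^i|^2$, which is positive definite. Hence
$\psi$ is strictly plurisubharmonic on a neighborhood of $K$, and we may
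assume that $\psi>0$ on the boundary of this neighborhood. For small
$\epsilon>0$, the part of it on which $\psi<\epsilon$ has the strictly
plurisubharmonic exhaustion function $1/(\epsilon-\psi)$.
\end{proof}

\begin{thm}\label{thm-u}
There is a non--constant analytic function $u:Y\to\R$ which is
$B$--invariant and homogeneous of degree zero.
\end{thm}
\begin{proof}
The polynomials $F_a^7$ and $G_a^6$ all have degree $42$. On
$\{F\neq0\}\subset V_\C$ we therefore have a morphism
$$
\Psi=\big([F],\ [F_1^7:\dots:F_{26}^7:G_1^6:\dots:G_{26}^6]\big)
$$
to $\C P^{25}\x\C P^{51}$, which is invariant under $B$ and dilations.
Let $Z$ be the Zariski closure of its image. The image is constructible,
so $Z$ is also its closure in the usual topology. The variety $Z$ is
irreducible and invariant under complex conjugation. It has dimension at
least two, because $[F]$ is not constant and varying $v$ changes $\Psi$
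but not $[F]$.

Write the points of $Z$ as $([f],[\alpha:\beta])$ with
$f,\alpha,\beta\in\C^{26}$. On $Z$ we have $\alpha_af_b^7=\alpha_bf_a^7$.
So the quotients $\alpha_a/f_a^7$ define a non--zero section of
$\mathcal O(-7,1)|_Z$. Its zero scheme is a Cartier divisor $\Delta$ with
support $Z\cap\{\alpha=0\}$. A point of $\Delta$ is the limit of a
sequence $\Psi(x_j)$ with $\epsilon_j\to0$. By Lemma \ref{lem-lim}(ii),
it lies in the image of the embedding
$$
\C P^{25}\to\C P^{25}\x\C P^{51},\qquad
[f]\mapsto\big([f],[0:\dots:0:f_1^6:\dots:f_{26}^6]\big).
$$
This embedding pulls $\mathcal O(7,-1)$ back to $\mathcal O(1)$. Hence
$\mathcal O(-\Delta)$ is ample on the reduction of $\Delta$, and thus on
$\Delta$. Let $\pi:Z\to Z_0$ be the contraction of $\Delta$. By
uniqueness, conjugation descends to an antiholomorphic involution of
$Z_0$, whose fixed set we denote by $K$.

We claim that $\Phi=\pi\circ\Psi$ extends holomorphically to a
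neighborhood of $Y$ in $V_\C$. Let $x\in Y$ with $F(x)=0$. Choose
disjoint neighborhoods of the finitely many points of $\pi(\Delta)$, each
relatively compact in the domain of a local embedding. By Lemma
\ref{lem-lim}(i), $\Phi$ maps the complement of $\{F=0\}$ in a small
complex ball around $x$ into their union. This complement is connected,
so it is mapped into just one of them. Riemann's extension theorem now
proves the claim.

On the dense subset $Y\cap\{F\neq0\}$, the map $\Phi$ has values in $K$
and is invariant under $B$ and dilations. By continuity the same holds on
$Y$. Moreover $\Phi|_Y$ is not constant, since $[F]$ is not constant on
real points and the image of $\Psi$ does not meet $\Delta$. By Lemma
\ref{lem-Stein}, some function $f$ which is holomorphic near $K$
separates two points of $\Phi(Y)$. We can take for $u$ the real or the
imaginary part of $f\circ\Phi|_Y$.
\end{proof}

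\begin{remark}\label{rem-u}
(i) The function $u$ is not rational. Otherwise its denominator in lowest
terms would be a homogeneous $U$--invariant polynomial of positive degree
which does not vanish at $\mathbf e$.

(ii) The contrast between Lemma \ref{lem-e} and Proposition \ref{prop-G}
is of the kind that drives Roberts' example \cite{Roberts}, in which the
action is not linear. A counterexample to Hilbert's fourteenth problem
for a linear action of the two--dimensional vector group was recently
given in \cite{H14}. We do not use results from either article.
\end{remark}

\subsection{Isotropy that cannot be linearized}\label{2.5}
Taking $w=u$ in \eqref{Gamma} produces curvature on a dense open set. To
get curvature at the critical points of $u$ as well, we use its higher
derivatives. For $k\geq1$ define
$$
w_k:Y\to V^{\otimes k}\otimes(V^*)^{\otimes k},\qquad
w_k(x)=x^{\otimes k}\otimes D^ku(x).
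$$
This map is analytic, $B$--equivariant, and homogeneous of degree zero.
The open set $Y_k=\{x\in Y:D^ku(x)\neq0\}$ is invariant under $B$ and
dilations.

\begin{lemma}\label{lem-wk}
The sets $Y_k$ increase with $k$, their union is $Y$, and $dw_k\neq0$ at
each point of $Y_k$.
\end{lemma}
\begin{proof}
Euler's identity gives $D^{k+1}u(x)(x,\cdot)=-kD^ku(x)$, so
$Y_k\subset Y_{k+1}$. The union is $Y$, since $u$ is analytic and
non--constant and $Y$ is connected. Finally,
$$
dw_k(a)=\Big(\sum x\otimes\dots\otimes a\otimes\dots\otimes x\Big)
\otimes D^ku(x)+x^{\otimes k}\otimes D^{k+1}u(x)(a,\cdot).
$$
For $a\notin\R x$ the tensor in brackets is linearly independent of
$x^{\otimes k}$, so $dw_k(a)\neq0$ if $x\in Y_k$.
\end{proof}

At a point of non--zero curvature, infinitesimal projective automorphisms
are determined by their one--jets \cite{KT}. The next result shows that
this does not lead to an invariant connection.

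\begin{thm}\label{thm-iso}
There are an analytic projective manifold, a point $o$ at which the Weyl
curvature is non--zero, and a group $U\cong\R^2$ of automorphisms fixing
$o$, with the following properties.

(i) No germ at $o$ of a linear connection is $U$--invariant. In
particular, the action of $U$ is not linearizable at $o$.

(ii) Each one--parameter subgroup of $U$ is analytically linearizable at
$o$ and preserves a connection in the projective class near $o$.
\end{thm}
\begin{proof}
Choose $k$ with $\mathbf e\in Y_k$. Apply Lemma \ref{lem-def} with
$w=w_k$, $V_1=0$ and $\Om=Y\x\R\x S^2W_0$. The group $U$ acts linearly on
$\VV$, trivially on the summand $\R$, and it preserves $\Ga$. It fixes
the ray $o$ through $(\mathbf e,0,0)$, at which the Weyl curvature is
non--zero by Lemma \ref{lem-wk}.

By Lemma \ref{lem-theta}, an invariant germ of a connection would give a
$U$--invariant linear form taking the value one on $\mathbf e$. This
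contradicts Lemma \ref{lem-e}. If the action were linear in some local
coordinates, the flat connection of these coordinates would be invariant.
So (i) follows.

For $0\neq t\in U$, multiplication by $t$ is injective on linear forms.
So there is a linear functional $\ell_0$ on quadratic forms with
$\ell_0(tp_1)=\om(t,p_1)$ for all $p_1$. Then $\ell=v-\ell_0(p_2)$ is
invariant under $\R t$ and satisfies $\ell(\mathbf e)=1$. Hence $\R t$
preserves $\nabla^\ell$ and acts linearly in the chart $\{\ell=1\}$ with
origin $o$.
\end{proof}

\section{Closed manifolds and projective compactifications}\label{3}

In this section we enlarge $V$ to a representation $\VV$ of a solvable
group $H$ and obtain a closed manifold as a quotient of an open cone in
$\VV$. The first enlargement makes the action of $B$ proper and
cocompact, without losing the points that lie over $\mathbf e$. Since $B$
is not unimodular, it has no lattice, and the second enlargement corrects
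this. Throughout, $W$ is a $B$--module of dimension at least two all of
whose weights are positive. It will be specified in Section \ref{3.4}.

\subsection{A proper and cocompact action}\label{3.1}
Let $A=\R\oplus U$ be the $B$--module given by $t\cdot(y,z)=(y,z+yt)$ and
$g_\la(y,z)=(y,\la z)$. Put $V'=A\oplus W$ and write its elements as
$x'=(y_0,z_0,\eta)$. Let $\delta\leq1$ be the reciprocal of the largest
weight of $V'$. For a non--zero vector in a $B$--module, let $m_-$ and
$m_+$ be the least and the greatest weight that occur in it. Note that
$m_-$ is $U$--invariant. For a pair $\xi=(x,x')$ of non--zero vectors
$x=(p,v)\in V$ and $x'\in V'$ we put
$$
m_\pm(\xi)=m_\pm(x)+\delta\,m_\pm(x')-\delta/2 .
$$
These numbers are never zero, and inspection of the weights gives
\begin{equation}\label{signs}
\begin{aligned}
m_-(\xi)<0&\iff p_1\neq0,\text{ or }(p_2,v)\neq0\text{ and }y_0\neq0,\\
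m_+(\xi)>0&\iff(p_3,p_4)\neq0,\text{ or }(p_2,v)\neq0\text{ and }
(z_0,\eta)\neq0 .
\end{aligned}
\end{equation}
We define
$$
\Om_1=\{\xi:m_-(\xi)<0<m_+(t\cdot\xi)\text{ for all }t\in U\}
\subset V\oplus V'.
$$
This set is invariant under $H_1=B\x\R_+\x\R_+$, where the last two
factors dilate $V$ and $V'$ separately.

Call $x\in V$ \emph{generic} if $p_1\neq0$ and no $U$--translate of $x$
has $p_3=p_4=0$. The remaining vectors form a semialgebraic set of
codimension two. From \eqref{signs} we read off that
\begin{equation}\label{inOm}
\begin{aligned}
(x,x')\in\Om_1&\quad\text{if $x$ is generic and $x'\neq0$,}\\
(x,x')\in\Om_1&\quad\text{if $x\in Y$, $y_0\neq0$ and $\eta\neq0$.}
\end{aligned}
\end{equation}
Conversely $(x,x')\in\Om_1$ implies $x\in Y$, so $\Om_1$ projects onto
$Y$.

\begin{prop}\label{prop-Om1}
The set $\Om_1$ is open and connected, and $H_1$ acts properly and
cocompactly on it.
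\end{prop}
\begin{proof}
Connectedness follows from the first line of \eqref{inOm}. For the other
claims we divide by $\R_+\x\R_+$ and view $\Om_1$ as a $B$--invariant
subset of the compact space
$\Sph(V\setminus\{0\})\x\Sph(V'\setminus\{0\})$. Choose Euclidean norms
for which the weight spaces are orthogonal. For $h=g_\la t\in B$ put
$$
\ka(h,\xi)=\log\frac{|hx|}{|x|}+\delta\log\frac{|hx'|}{|x'|}
-\frac\delta2\log\la .
$$
Then $\ka(h'h,\xi)=\ka(h',h\xi)+\ka(h,\xi)$. Non--zero components of
$\xi$ stay bounded away from zero near $\xi$. So there is a constant $C$
such that for all $\tilde\xi$ near $\xi$ and all $\la>0$
\begin{equation}\label{lower}
\ka(g_\la,\tilde\xi)\geq
\max\{m_-(\xi)\log\la,\ m_+(\xi)\log\la\}-C .
\end{equation}
For $\tilde\xi=\xi$, the two sides differ by a bounded amount. It follows
that $\inf_h\ka(h,\xi)=-\infty$ whenever $\xi\notin\Om_1$. We claim that,
on the other hand,
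\begin{equation}\label{claim}
\xi_j\to\xi\in\Om_1\text{ and }h_j\to\infty\text{ in }B
\quad\Longrightarrow\quad\ka(h_j,\xi_j)\to+\infty .
\end{equation}

In proving this we may pass to subsequences. Write $h_j=g_{\la_j}t_j$. If
$t_j\to t$, then $\la_j$ tends to $0$ or $\infty$, and the claim follows
from \eqref{lower} at the point $t\cdot\xi$. So assume that
$r_j=|t_j|\to\infty$. We may also assume that
$\hat t_j=t_j/r_j\to\hat t\neq0$ and that
$\xi_j^*=g_{1/r_j}\xi_j$ converges to a point $\xi^*=(x^*,x'^*)$. Since
$h_j=g_{\la_jr_j}\hat t_j\,g_{1/r_j}$, we have
$$
\ka(h_j,\xi_j)=\ka(g_{1/r_j},\xi_j)+\ka(\hat t_j,\xi^*_j)
+\ka(g_{\la_jr_j},\hat t_j\cdot\xi_j^*).
$$
The first term tends to $+\infty$ by \eqref{lower}, and the second is
bounded. By \eqref{lower} the third is bounded below, provided that
\begin{equation}\label{limit}
m_-(\hat t\cdot\xi^*)<0<m_+(\hat t\cdot\xi^*).
\end{equation}

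We check \eqref{limit} using \eqref{signs}. Observe that a non--zero
element of $U$ moves any non--zero vector of $V_{-1}$ to a vector with
$p_1\neq0$ and $p_3\neq0$. If $\xi$ has $p_1\neq0$, then $x^*\in V_{-1}$,
and \eqref{limit} follows. Otherwise $\xi$ has $(p_2,v)\neq0$ and
$y_0\neq0$. Then $x^*$ has $p_3=p_4=0$, and $x'^*$ has weight zero.
Hence $\hat t\cdot x'^*$ has $y_0\neq0$ and $z_0\neq0$. Moreover
$m_-(\hat t\cdot x^*)=m_-(x^*)\leq0$. Finally
$\hat t\cdot x^*\notin V_{-1}$, by the observation applied to $-\hat t$,
so $m_+(\hat t\cdot x^*)\geq0$. Thus \eqref{limit} holds in this case
too, and \eqref{claim} is proved.

Suppose that points $\xi_j\notin\Om_1$ converge to $\xi\in\Om_1$. Then
there are $h_j$ with $\ka(h_j,\xi_j)\to-\infty$. These must tend to
infinity, which contradicts \eqref{claim}. So $\Om_1$ is open. If $\xi_j$
and $h_j\xi_j$ both converge in $\Om_1$ and $h_j\to\infty$, then
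\eqref{claim} applies to both $\ka(h_j,\xi_j)$ and
$\ka(h_j^{-1},h_j\xi_j)=-\ka(h_j,\xi_j)$. This is impossible, so the
action is proper. Finally, the set
$\{\xi:\ka(h,\xi)\geq0\text{ for all }h\}$ is compact and contained in
$\Om_1$. It meets each orbit in $\Om_1$, because $\ka(\cdot,\xi)$ attains
its minimum by \eqref{claim}.
\end{proof}

\subsection{Passing to a group with a lattice}\label{3.2}
Take four further copies of the vector space $A$, with coordinates
$(y_i,z_i)$ for $i=1,\dots,4$. We let $(t',t'')\in U\x U$ act by
$z_i\mapsto z_i+y_it'$ for $i=1,2$ and by $z_i\mapsto z_i+y_it''$ for
$i=3,4$. This preserves the vectors
$$
\zeta=y_1z_2-y_2z_1\in U,\qquad\zeta'=y_3z_4-y_4z_3\in U .
$$
We let $a\in\R^4$ act by
\begin{equation}\label{torus}
(y_i,z_i)\mapsto e^{a_i}(y_i,e^{\pm\beta}z_i),\qquad\beta=2(a_4-a_2),
\end{equation}
with the upper sign for $i=1,2$ and the lower sign for $i=3,4$. This
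defines an action of $H_2=(U\x U)\rtimes\R^4$ on $A^4$. Now consider the
cyclically ordered list
\begin{equation}\label{list}
y_4,\quad y_1,\quad y_3,\quad y_2,\quad\zeta,\quad\zeta'.
\end{equation}
Let $\Om_2\subset A^4$ be the open set of points at which the vanishing
entries of this list are contained in a pair of neighbors. It is
connected, since its complement has codimension two.

We use the following fact about toric quotients
\cite[Theorem 2.2]{PU}. Let $n_1,\dots,n_m$ generate the rays of a
complete simplicial fan. Let $\mathcal U\subset\C^m$ consist of the
points for which the $n_i$ belonging to the vanishing coordinates span a
cone of the fan. Then the group $\{b\in\R^m:\sum b_in_i=0\}$, which
multiplies the coordinates by the $e^{b_i}$, acts properly on
$\mathcal U$ with compact quotient.

\begin{lemma}\label{lem-Om2}
The group $H_2$ acts properly and cocompactly on $\Om_2$.
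\end{lemma}
\begin{proof}
On $\Om_2$ we have $(y_1,y_2)\neq0$ and $(y_3,y_4)\neq0$. So the map
\eqref{list} is a principal $U\x U$--bundle over the set $Q$ of all lists
satisfying the condition on neighbors. It remains to show that $\R^4$
acts properly and cocompactly on $Q$. The vectors
$$
(-3,-1),\quad(-1,-1),\quad(1,-1),\quad(3,-1),\quad(1,1),\quad(-1,1)
$$
generate, in cyclic order, the rays of a complete fan in $\R^2$.
Replacing $\zeta$ and $\zeta'$ by their norms gives a proper map
$Q\to\mathcal U$. This map is equivariant for the injective homomorphism
$$
a\mapsto b=(a_4,\ a_1,\ a_3,\ a_2,\ a_1+a_2+\beta,\ a_3+a_4-\beta).
$$
One computes $\sum b_in_i=(4a_2-4a_4+2\beta,\,0)=0$. For dimension
reasons the homomorphism is onto the group in the quoted result, and the
claim follows.
\end{proof}

We combine the two constructions by putting
$$
\VV=V\oplus V'\oplus A^4,\qquad\Om=\Om_1\x\Om_2 .
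$$
The group $H_2$ acts trivially on $V\oplus V'$. We let $g_\la\in H_1$ act
on $A^4$ by multiplying $z_1$ and $z_2$ by $\la^{-1}$, while the
subgroups $U$ and $\R_+\x\R_+$ of $H_1$ act trivially on $A^4$. Then
$H_1$ preserves $\Om_2$ and normalizes $H_2$. The group
$H=H_1\ltimes H_2$ contains the dilations of $\VV$.

\begin{prop}\label{prop-M}
We have $H=\R_+\x H'$, where $\R_+$ is the group of dilations and $H'$
contains a cocompact lattice $\La$. The quotient
$M=\La\backslash\Sph(\Om)$ is a closed connected analytic manifold of
dimension $29+\dim W$.
\end{prop}
\begin{proof}
We have $H=U^3\rtimes T$ with $T\cong\R^7$. The group $T$ acts on the
three copies of $U$ by the scalars $(\la,\la^{-1}e^\beta,e^{-\beta})$,
and every triple of positive numbers with product one occurs. Hence we
can write $T=\R_+\x T'\x T''$, where $T'$ maps isomorphically onto the
group of such triples and $T''\cong\R^4$ centralizes $U^3$. Put
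$H'=U^3\rtimes(T'\x T'')$.

Let $\mathfrak o$ be the ring of integers of a totally real cubic field.
The three real embeddings make $\mathfrak o^2$ a lattice in
$U^3=(\R^2)^3$. By Dirichlet's unit theorem, they make the group of
totally positive units a lattice in $T'$, and this lattice normalizes
$\mathfrak o^2$. Together with any lattice in $T''$, these two groups
generate a cocompact lattice $\La\subset H'$.

The quotient $H/H_2=H_1$ acts properly and cocompactly on $\Om_1$. The
normal subgroup $H_2$ fixes $\Om_1$ pointwise and acts properly and
cocompactly on $\Om_2$. It follows that $H$ acts properly and cocompactly
on $\Om$, and hence so does $\La$ on $\Sph(\Om)$. The latter action is
free, since $H'$ has no elements of finite order other than the identity.
Finally, $\dim\VV=15+3+\dim W+12$.
\end{proof}

\subsection{The flow}\label{3.3}
We regroup the coordinates on $\VV$ as $(x,c,\xi_+,\xi_-)$, where
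$x\in V$ and
$$
c=(y_1,z_1,y_3,z_3),\qquad\xi_+=(\eta,y_2,z_2),\qquad
\xi_-=(y_0,z_0,y_4,z_4).
$$
This decomposition is $H$--invariant. Let $\ph_\tau$ be the linear map
which multiplies $\xi_+$ by $e^{-\tau}$ and fixes the other coordinates.
It preserves $\Om$ and commutes with $H$, so it induces a flow on $M$.
Let $\psi_\tau$ be the analogous map for $\xi_-$. The composition
$\ph_\tau\psi_\tau$ dilates $V'$ and acts on $A^4$ by
$a=(0,-\tau,0,-\tau)$, for which $\beta=0$. Thus
\begin{equation}\label{phipsi}
\ph_\tau\psi_\tau\in H .
\end{equation}
The coordinate $y_1$ is fixed by $\ph_\tau$ and is multiplied by positive
constants under $H$. So $\Om^+=\Om\cap\{y_1\geq0\}$ is invariant.

\begin{prop}\label{prop-ess}
Let $\tau\neq0$. There is no continuous one--form $\theta$ on $\Om^+$
with $\theta(E)=1$ which is invariant under dilations, $\La$ and
$\ph_\tau$.
\end{prop}
\begin{proof}
Suppose that $\theta$ is such a form, and assume without loss of
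generality that $\tau>0$. For $h\in H'$, the form $h^*\theta$ depends
only on the coset $\La h$. Averaging over the invariant probability
measure of the compact space $\La\backslash H'$, we may assume that
$\theta$ is $H$--invariant. This keeps the other properties, because $H'$
commutes with dilations and with $\ph_\tau$. By \eqref{phipsi}, $\theta$
is then also invariant under $\psi_\tau$. We view $\theta$ as a
continuous map $\Om^+\to\VV^*$.

We first show that $\theta$ does not involve $\xi_\pm$. Fix a generic $x$
and a $c$ with $y_1>0$ and $y_3\neq0$. Call $\xi_+$ generic if $\eta$,
$y_2$ and $\zeta$ are non--zero, and call $\xi_-$ generic if $y_0$, $y_4$
and $\zeta'$ are non--zero. Both conditions are dense. If $\xi_-$ is
generic, then $(x,c,\xi_+,\xi_-)\in\Om^+$ for every $\xi_+$, including
$\xi_+=0$. This follows from \eqref{inOm} and the fact that $y_2$ and
$\zeta$ are neighbors in \eqref{list}. Invariance under $\ph_{j\tau}$ for
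$j\to\infty$ gives
$$
\theta_{(x,c,\xi_+,\xi_-)}(\dot x,\dot c,\dot\xi_+,\dot\xi_-)
=\theta_{(x,c,0,\xi_-)}(\dot x,\dot c,0,\dot\xi_-).
$$
Since $\zeta'$ and $y_4$ are neighbors as well, the same argument applies
to $\psi_\tau$, with the roles of $\xi_+$ and $\xi_-$ exchanged. So for
generic $\xi_\pm$, the covector $\theta_{(x,c,\xi_+,\xi_-)}$ annihilates
the $\xi_\pm$--directions and is independent of $\xi_\pm$. Any two points
of $\Om^+$ with the same $(x,c)$ can be approximated by two such generic
points which again share their $(x,c)$. By continuity, $\theta$
annihilates the $\xi_\pm$--directions on all of $\Om^+$ and depends only
on $(x,c)$.

Now we put $x=\mathbf e$. Let $\mathcal Q$ be the set of $c$ such that
$(\mathbf e,c,\xi_+,\xi_-)\in\Om^+$ for some $\xi_\pm$. By the second
line of \eqref{inOm}, $\mathcal Q$ contains all $c$ with $y_1,y_3>0$. It
also contains all $c$ with $y_1=y_3=0$, $z_1\neq0$ and $z_3\neq0$.
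Indeed, for $y_2=y_4=1$ only the neighbors $y_1$ and $y_3$ vanish in
\eqref{list}. The covector $\theta_{(\mathbf e,c)}$ depends continuously
on $c\in\mathcal Q$.

The subgroup $U\subset H_1$ fixes $\mathbf e$ and $c$. Hence the
restriction of $\theta_{(\mathbf e,c)}$ to $V$ is $U$--invariant, and it
vanishes on $\mathbf e$ by Lemma \ref{lem-e}. Restricting
$\theta_{(\mathbf e,c)}$ to the $c$--directions therefore gives a
continuous $H_2$--invariant one--form $\vartheta$ on $\mathcal Q$ with
$\vartheta_c(c)=1$.

The group $H_2$ acts transitively on the region $\{y_1,y_3>0\}$. The
elements $a=(0,a_2,0,0)$ fix $c=(1,0,1,0)$ and rescale $z_1$ and $z_3$
non--trivially. So at this point $\vartheta$ is a combination of $dy_1$
and $dy_3$. By invariance we get
$$
\vartheta=b_1\frac{dy_1}{y_1}+b_3\frac{dy_3}{y_3}
$$
on the whole region, for constants with $b_1+b_3=1$. This form is
unbounded near the points of $\mathcal Q$ with $y_1=y_3=0$, which is a
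contradiction.
\end{proof}

\subsection{The counterexamples}\label{3.4}
It remains to choose $W$ and to put the projective structure of Section
\ref{2.1} on $M$.

\begin{thm}\label{main}
For each $n\geq31$ there are a closed connected analytic manifold $M$ of
dimension $n$, an analytic projective structure on $M$, and an analytic
flow $\ph_\tau$ of automorphisms, with the following properties.

(i) The Weyl curvature is non--zero on a dense open subset of $M$. For
all sufficiently large $n$, the example can be chosen so that the Weyl
curvature vanishes nowhere.

(ii) For $\tau\neq0$, no continuous linear connection on $TM$ is
invariant under $\ph_\tau$. In particular, the flow is essential.

(iii) The manifold $M$ is the union of two flow invariant compact
manifolds $\barm_\pm$, which meet in their common boundary. The interior
of each carries a flow invariant, analytic, Ricci flat connection in the
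projective class, which is projectively compact of order one. The
conclusion of (ii) already holds on each of $\barm_\pm$.
\end{thm}
\begin{proof}
We take $w:Y\to W_0$ to be one of two maps. The first choice is the
function $u$ from Theorem \ref{thm-u}, with the trivial module $W_0=\R$.
Then $dw\neq0$ on a dense open subset of $Y$. For the second choice,
recall that $\Om_1$ projects onto $Y$. By Proposition \ref{prop-Om1}, $Y$
is covered by the images of a compact subset under $B$ and dilations. So
Lemma \ref{lem-wk} shows that $Y=Y_k$ for some $k$. We take $w=w_k$, for
which $dw$ vanishes nowhere.

For $r\geq0$ put $W=\R\oplus S^2W_0\oplus\R^r$, with the trivial action
on the first and last summand. Then multiply the action of $g_\la$ on all
of $W$ by a power of $\la$, so that all weights become positive. Let $M$
be the manifold from Proposition \ref{prop-M}. For $w=u$ it has dimension
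$31+r$, and for $w=w_k$ we obtain all sufficiently large dimensions.

Let $s$ be the coordinate on the first summand of $W$, and define $\Ga$
on $\Om$ by \eqref{Gamma}. It is $B$--invariant, since $w$ is
equivariant. It is invariant under dilations of $V$, since $w$ has
homogeneity zero. It is invariant under dilations of $W$, since it is
linear in $s$ and has values in $W$. It does not involve the five copies
of $A$. Hence $\Ga$ is invariant under $H$ and $\ph_\tau$. By Lemma
\ref{lem-def} we obtain a flow invariant analytic projective structure on
$M$ which satisfies (i).

Let $\barm_\pm\subset M$ be the images of $\Om\cap\{\pm y_1\geq0\}$. The
elements of $\La$ and the flow preserve $\Ga$ and multiply $y_1$ by
positive constants. Thus they preserve the Ricci flat connections
$\nabla^{\pm y_1}$, which descend to the interiors of $\barm_\pm$. Near a
boundary point, lift to $\Sph(\Om)$ and choose $\ell\in V^*$ which is
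positive at the point. Then $\rho=\pm y_1/\ell$ is a local defining
function. By Lemma \ref{lem-def} we have
$\nabla^{\pm y_1}+d\rho/\rho=\nabla^\ell$, and this connection is
analytic across the boundary. This proves projective compactness of order
one.

Finally, suppose that $\ph_\tau$ with $\tau\neq0$ preserves a continuous
linear connection on $\barm_+$. Its lift to $\Sph(\Om^+)$ is invariant
under $\La$ and $\ph_\tau$. Lemma \ref{lem-theta} then gives a one--form
which contradicts Proposition \ref{prop-ess}. The map changing the sign
of $(y_1,z_1)$ preserves $\Om$, commutes with $H$ and the flow, and
exchanges $\barm_+$ and $\barm_-$. So the same conclusion holds on
$\barm_-$. This proves (iii), and (ii) follows by restriction.
\end{proof}

\begin{remark}\label{rem-main}
(i) The connections in part (iii) have parallel volume densities locally,
so the results of \cite[Section 3.2]{CG} apply near each boundary point.
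In that language, $y_1$ is a local normal solution of the first BGG
equation on densities of weight one, and the hypersurface at infinity is
totally geodesic. Thus the flow behaves like a translation of affine
space: it is affine in the interior and becomes essential when the
boundary is attached.

(ii) Proposition \ref{prop-ess} does not refer to $\Ga$. So the flow is
essential for each of the projective structures defined by
$\epsilon\Ga$ with $\epsilon\in\R$. This is an analytic family in which
only the member with $\epsilon=0$ is flat.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alt} J.~Alt, \emph{Essential parabolic structures and their
infinitesimal automorphisms}, SIGMA \textbf{7} (2011), 039.

\bibitem{BDHK} G.~B\'erczi, B.~Doran, T.~Hawes, F.~Kirwan,
\emph{Geometric invariant theory for graded unipotent groups and
applications}, J. Topol. \textbf{11} (2018), 826--855.

\bibitem{BD} I.~Biswas, S.~Dumitrescu, \emph{Holomorphic projective
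connections on compact complex threefolds}, arXiv:2005.08272.

\bibitem{BMR} A.V.~Bolsinov, V.S.~Matveev, S.~Rosemann, \emph{Local
normal forms for c-projectively equivalent metrics and proof of the
Yano--Obata conjecture in arbitrary signature. Proof of the projective
Lichnerowicz conjecture for Lorentzian metrics}, arXiv:1510.00275.

\bibitem{CG} A.~\v Cap, A.R.~Gover, \emph{Projective compactifications
and Einstein metrics}, J. Reine Angew. Math. \textbf{717} (2016), 47--75.

\bibitem{CM} A.~\v Cap, K.~Melnick, \emph{Essential Killing fields of
parabolic geometries}, Indiana Univ. Math. J. \textbf{62} (2013),
1917--1953.

\bibitem{CCM} J.S.~Case, S.N.~Curry, V.S.~Matveev, \emph{On the
Lichnerowicz conjecture for CR manifolds with mixed signature},
arXiv:1802.00083.

\bibitem{Erickson} J.W.~Erickson, \emph{Higher rank parabolic geometries
with essential automorphisms and nonvanishing curvature},
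arXiv:2202.08881.

\bibitem{Frances} C.~Frances, \emph{About pseudo-Riemannian Lichnerowicz
conjecture}, Transform. Groups \textbf{20} (2015), 1015--1022.

\bibitem{FM1} C.~Frances, K.~Melnick, \emph{Formes normales pour les
champs conformes pseudo-riemanniens}, Bull. Soc. Math. France
\textbf{141} (2013), 377--421.

\bibitem{FM2} C.~Frances, K.~Melnick, \emph{The Lorentzian Lichnerowicz
conjecture for real-analytic, three-dimensional manifolds}, J. Reine
Angew. Math. \textbf{803} (2023), 183--218.

\bibitem{Grauert} H.~Grauert, \emph{\"Uber Modifikationen und
exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962),
331--368.

\bibitem{H14} \emph{Hilbert's 14th problem for
$\mathbb G_a\times\mathbb G_a$}, preprint, arXiv:2612.09366.

\bibitem{KN} G.~Kempf, L.~Ness, \emph{The length of vectors in
representation spaces}, Lecture Notes in Math. \textbf{732}, Springer,
1979, 233--243.

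\bibitem{Kostant} B.~Kostant, \emph{Lie algebra cohomology and the
generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961),
329--387.

\bibitem{KT} B.~Kruglikov, D.~The, \emph{Jet-determination of symmetries
of parabolic geometries}, arXiv:1604.07149.

\bibitem{Ferrand} J.~Lelong-Ferrand, \emph{Transformations conformes et
quasi-conformes des vari\'et\'es riemanniennes compactes}, Acad. Roy.
Belg. Cl. Sci. M\'em. Collect. \textbf{39} (1971), no.~5.

\bibitem{LV} S.~L\'opez de Medrano, A.~Verjovsky, \emph{A new family of
complex, compact, non-symplectic manifolds}, Bol. Soc. Brasil. Mat.
\textbf{28} (1997), 253--269.

\bibitem{Matveev} V.S.~Matveev, \emph{Proof of the projective
Lichnerowicz--Obata conjecture}, J. Differential Geom. \textbf{75}
(2007), 459--502.

\bibitem{Melnick} K.~Melnick, \emph{Rigidity of transformation groups in
differential geometry}, arXiv:2009.13937.

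\bibitem{NO} T.~Nagano, T.~Ochiai, \emph{On compact Riemannian manifolds
admitting essential projective transformations}, J. Fac. Sci. Univ. Tokyo
Sect. IA Math. \textbf{33} (1986), 233--246.

\bibitem{Narasimhan} R.~Narasimhan, \emph{The Levi problem for complex
spaces II}, Math. Ann. \textbf{146} (1962), 195--216.

\bibitem{Obata} M.~Obata, \emph{The conjectures on conformal
transformations of Riemannian manifolds}, J. Differential Geom.
\textbf{6} (1971), 247--258.

\bibitem{OT} K.~Oeljeklaus, M.~Toma, \emph{Non-K\"ahler compact complex
manifolds associated to number fields}, Ann. Inst. Fourier \textbf{55}
(2005), 161--171.

\bibitem{PU} T.~Panov, Y.~Ustinovsky, \emph{Complex-analytic structures
on moment-angle manifolds}, Mosc. Math. J. \textbf{12} (2012), 149--172.

\bibitem{Roberts} P.~Roberts, \emph{An infinitely generated symbolic
blow-up in a power series ring and a new counterexample to Hilbert's
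fourteenth problem}, J. Algebra \textbf{132} (1990), 461--473.

\bibitem{Thaddeus} M.~Thaddeus, \emph{Geometric invariant theory and
flips}, J. Amer. Math. Soc. \textbf{9} (1996), 691--723.

\bibitem{Zeghib} A.~Zeghib, \emph{On discrete projective transformation
groups of Riemannian manifolds}, Adv. Math. \textbf{297} (2016), 26--53.

\end{thebibliography}

\end{document}
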